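\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hq}{\mathbb H}
\newcommand{\K}{\mathbb K}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Rea}{\operatorname{Re}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\title{Isodiametric inequalities in symmetric spaces of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

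\begin{document}
\maketitle

\begin{abstract}
We solve the isodiametric problem for positive definite matrices, for the
Siegel upper half-space, and for every symmetric space of noncompact type
whose irreducible factors come from complex groups or from classical groups
with a reduced root system. Balls are the only maximizers, for the Riemannian
distance and for every invariant Finsler distance. The result follows from a
sharp Pr\'ekopa--Leindler inequality for the vector-valued distance. The heat
flow, together with an inequality on each Weyl chamber, reduces it to a
Blaschke--Santal\'o inequality with respect to a cost on the flag manifold.
This reduction holds in every symmetric space of noncompact type. We prove
the cost inequality by Steiner symmetrization for the real groups and by
Berndtsson's convexity theorem for the complex ones.
\end{abstract}

\section{Introduction and main results}

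The isodiametric inequality says that a compact set $A\subset\R^n$ of
diameter at most $2R$ satisfies
\begin{equation}\label{eq:classical}
 |A|\le |B(0,R)|,
\end{equation}
with equality only for balls. It is due to Bieberbach \cite{Bie} in the plane
and to Urysohn \cite{Ury} in general. Busemann \cite{Bus} extended the
inequality to normed spaces, and Schmidt \cite{Sch} proved it on the sphere
and in real hyperbolic space. B\"or\"oczky and Sagmeister gave a proof of
Schmidt's theorem by two-point symmetrization \cite{BS1} and later obtained a
stability version \cite{BS2}.

Homogeneity of the space is not enough for \eqref{eq:classical}: Rigot
\cite{Rig} showed that it fails in many Carnot groups. In a symmetric space of
noncompact type, every boundary point of a ball has a diametrically opposite
point, so balls are the natural candidates. However, the classical proofs use
a linear structure or reflections in hypersurfaces, and an irreducible
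symmetric space of nonconstant curvature has neither. The Riemannian
Pr\'ekopa--Leindler inequality of Cordero-Erausquin, McCann and
Schmuckenschl\"ager \cite{CMS} and the nonabelian Brunn--Minkowski inequality
of Jing, Tran and Zhang \cite{JTZ} apply to these spaces, but they do not give
the sharp bound in negative curvature. The related isoperimetric problem in
rank one is treated in a recent preprint of Kalaj \cite{Kal}. To our
knowledge, the isodiametric problem has not been solved in any irreducible
space of higher rank, including $SL_3(\R)/SO(3)$.

Our approach comes from the work of Kolesnikov, Livshyts and Rotem \cite{KLR}
on Blaschke--Santal\'o inequalities in which a cost takes the place of the
inner product. They apply Pr\'ekopa--Leindler on each orthant, and they
isolate a convexity condition on the cost, the Steiner condition, under which
symmetrization improves the inequality. We use the same two steps, with Weyl
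chambers as orthants and with a cost on the flag manifold.

Let $X=G/K$ be a symmetric space of noncompact type, possibly multiplied by a
Euclidean space, and let $o$ be its base point. Fix a Cartan subspace $\fa$
and a closed Weyl chamber $\fa^+$. The vector-valued distance
$\kappa(x,y)\in\fa^+$ is defined by
\[
 x=\gamma o,\qquad y=\gamma e^{\kappa(x,y)}o
 \qquad\text{for some }\gamma\in G.
\]
The Riemannian distance is $d=|\kappa|$. More generally, a norm $\|\cdot\|$ on
$\fa$ which is invariant under the Weyl group defines the invariant Finsler
distance $\|\kappa\|$. Volume is always Riemannian volume.

We call $X$ \emph{admissible} if each noncompact simple ideal of the Lie
algebra of $G$ is either a complex simple Lie algebra or one of
\begin{equation}\label{eq:list}
 \mathfrak{sl}_n(\R),\quad \mathfrak{sl}_n(\Hq),\quad
 \mathfrak{sp}_{2n}(\R),\quad \mathfrak{so}(p,q),\quad
 \mathfrak{su}(n,n),\quad \mathfrak{sp}(n,n),\quad \mathfrak{so}^*(4n).
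\end{equation}
These are the classical real forms with a reduced restricted root system. We
do not settle the problem for the other real forms; see
Section~\ref{sec:remaining}.

\begin{theorem}\label{thm:iso}
Let $X$ be admissible, with the Riemannian distance or an invariant Finsler
distance. Let $R>0$, and let $A,B\subset X$ be compact sets such that every
point of $A$ is within distance $2R$ of every point of $B$. Then
\[
 |A|\,|B|\le |B(o,R)|^2,
\]
with equality if and only if $A=B$ is a closed ball of radius $R$. In
particular, balls are the only compact sets of maximal volume among those of
diameter at most $2R$.
\end{theorem}

Theorem~\ref{thm:iso} is a consequence of the following functional inequality.
We identify a function $F$ on $\fa^+$ with the $K$-invariant function
$F(\kappa(o,x))$ on $X$.

\begin{theorem}\label{thm:PL}
Let $X$ be admissible. Let $f,g:X\to[0,\infty)$ and $F:\fa^+\to[0,\infty)$ be
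integrable on $X$. If
\begin{equation}\label{eq:hyp}
 f(x)g(y)\le F\bigl(\tfrac12\kappa(y,x)\bigr)^2
 \qquad\text{for all }x,y\in X,
\end{equation}
then
\begin{equation}\label{eq:PL}
 \int_X f\int_X g\le\left(\int_X F\right)^2.
\end{equation}
\end{theorem}

No monotonicity or concavity of $F$ is assumed. For $X=\R^n$ this is the
Pr\'ekopa--Leindler inequality. The constant is sharp, and no curvature
correction appears.

We next describe the cost inequality. Let $\theta$ be the Cartan involution,
let $P$ be the minimal parabolic subgroup determined by $\fa^+$, and let
$Q\supset P$ be a parabolic subgroup with nilradical $\mathfrak u$. Put
$\chi_Q(q)=|\det_\R(\Ad q|_{\mathfrak u})|$. A \emph{density} on $G/Q$ is a
continuous function $m:G\to[0,\infty)$ with
$m(\gamma q)=\chi_Q(q)^{-1}m(\gamma)$ for $q\in Q$. We say that $G/Q$ has the
\emph{Santal\'o property} if any two densities satisfy
\begin{equation}\label{eq:S}
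 m_1(\gamma)\,m_2(\theta\gamma)\le1\ \text{ for all }\gamma\in G
 \quad\Longrightarrow\quad
 \int_K m_1\,dk\int_K m_2\,dk\le1.
\end{equation}
For real projective space, this is the Blaschke--Santal\'o inequality for the
spherical logarithmic cost \cite[Theorem~8.1]{KLR}.

\begin{theorem}\label{thm:transfer}
Let $X$ be any symmetric space of noncompact type, possibly with a Euclidean
factor. If $G/P$ has the Santal\'o property, then \eqref{eq:hyp} implies
\eqref{eq:PL}.
\end{theorem}

\begin{theorem}\label{thm:flag}
If $X$ is admissible, then $G/P$ has the Santal\'o property.
\end{theorem}

Theorem~\ref{thm:PL} follows at once from these two results. Their proofs use
several further ideas from the literature. Heat-flow proofs of
Pr\'ekopa--Leindler are due to Borell \cite{Bor} and to Barthe and
Cordero-Erausquin \cite{BC}, and our pairing of points by a geodesic symmetry
is related to Kendall's mirror coupling \cite{Ken}. The symmetrization proof
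of the Blaschke--Santal\'o inequality goes back to Meyer and Pajor \cite{MP};
Milman and Yehudayoff \cite{MY} used Steiner symmetrization for integrals over
Grassmannians. For complex groups we follow Cordero-Erausquin's interpolation
proof of Santal\'o's inequality \cite{CE}, with the complex Legendre duality of
Berndtsson, Cordero-Erausquin, Klartag and Rubinstein \cite{BCKR}.

Section~\ref{sec:chamber} proves Theorem~\ref{thm:transfer}.
Section~\ref{sec:steiner} treats the real groups, and
Section~\ref{sec:complex} treats the complex groups and completes the proof of
Theorem~\ref{thm:flag}. The equality cases, the proof of
Theorem~\ref{thm:iso} and the examples are in Section~\ref{sec:equality}.

\section{Preliminaries}\label{sec:prelim}

We refer to \cite{Hel,Kna} for the structure theory. The group $G$ is the
product of a vector group and a connected semisimple group with finite center.
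Write $\fg=\fk\oplus\fp$, and let $\iota$ be the geodesic symmetry at $o$, so
that $\iota(\gamma o)=\theta(\gamma)o$. The Euclidean factor is included in
$\fa$. We have $P=M\exp(\fa)N$ and $\chi_P(e^\lambda)=e^{2\rho(\lambda)}$,
where $\rho$ is half the sum of the positive roots, counted with their
multiplicities $m_\alpha$. Haar measures on compact groups have mass one.

With a suitable Lebesgue measure on $\fa$, polar coordinates read
\begin{equation}\label{eq:polar}
 \int_X f=\int_K\int_{\fa^+}f(ke^{\lambda}o)\,\delta(\lambda)\,d\lambda\,dk,
 \qquad
 \delta(\lambda)=\prod_{\alpha>0}\bigl(2\sinh\alpha(\lambda)\bigr)^{m_\alpha}.
\end{equation}
Applying $\iota$ gives the same formula with $e^{-\lambda}$ in place of
$e^\lambda$. The vector-valued distance satisfies
\begin{equation}\label{eq:lip}
 |\kappa(x,y)-\kappa(x',y')|\le d(x,x')+d(y,y');
\end{equation}
see \cite[Lemma~2.3]{Kas}. For a density $m$ on $G/Q$, we have
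\begin{equation}\label{eq:invariance}
 \int_K m(\gamma k)\,dk=\int_K m(k)\,dk\qquad(\gamma\in G).
\end{equation}

Write $f_t=e^{t\Delta}f$, and let $h_t$ be the heat kernel. The heat flow
preserves mass and commutes with isometries. Regard $\rho$ as a vector in
$\fa$. Anker and Setti \cite{AS}, see also \cite{APZ}, proved that for every
$\eta>0$,
\begin{equation}\label{eq:concentration}
 \lim_{t\to\infty}\int_{\{|\kappa(o,x)-2t\rho|>\eta t\}}h_t(o,x)\,dx=0.
\end{equation}
For the equality cases we also need the following weak form of the estimates
in \cite{AJ}:
\begin{equation}\label{eq:gaussian}
 C^{-1}e^{-d(x,y)^2/3}\le h_1(x,y)\le Ce^{-d(x,y)^2/5}.
\end{equation}

Every pair of points has the form $(\gamma y,\gamma\iota y)$, and
$\kappa(\iota y,y)=2\kappa(o,y)$. Thus \eqref{eq:hyp} is equivalent to
\begin{equation}\label{eq:hyp2}
 f(\gamma y)\,g(\gamma\iota y)\le F(y)^2\qquad(\gamma\in G,\ y\in X).
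\end{equation}
The map $(\gamma,y)\mapsto(\gamma y,\gamma\iota y)$ is proper. If $f,g$ are
upper semicontinuous with compact support, the smallest possible $F$ is
therefore
\[
 F_{f,g}(y)=\max_{\gamma\in G}\sqrt{f(\gamma y)g(\gamma\iota y)}.
\]
It has compact support, and it is continuous when $f$ and $g$ are. If
compactly supported continuous functions $f^j,g^j$ decrease to $f,g$, then
$F_{f^j,g^j}$ decreases to $F_{f,g}$ by compactness. Together with inner
regularity, this shows that it suffices to prove \eqref{eq:PL} when $f,g,F$
are continuous and compactly supported.

\section{The heat flow and the chamber-wise inequality}\label{sec:chamber}

The space $X$ need not be admissible in this section. We first show that the
hypothesis survives the heat flow.

\begin{lemma}\label{lem:heat}
Let $f,g\ge0$ be upper semicontinuous, with compact support and positive
integrals, and let $F$ be bounded. If $f,g,F$ satisfy \eqref{eq:hyp}, then so
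do $f_t,g_t,F_t$ for every $t>0$.
\end{lemma}

\begin{proof}
By the approximation above, we may assume that all three functions are
continuous with compact support. On $G\times X\times[0,\infty)$, set
\[
 u(\gamma,y,t)=\sqrt{f_t(\gamma y)\,g_t(\gamma\iota y)},
 \qquad \Psi=u-F_t(y).
\]
Both factors under the square root solve the heat equation in $(y,t)$. Let
$a$ and $b$ be the gradients in $y$ of their logarithms. For $t>0$,
\[
 (\partial_t-\Delta_y)\Psi
 =u\left(\frac{|a|^2+|b|^2}2-\frac{|a+b|^2}4\right)=\frac u4\,|a-b|^2.
\]
For $\xi\in\fp$, let $\xi^*$ be the associated Killing field. Since
$e^{r\xi}\iota=\iota e^{-r\xi}$,
\[
 D\Psi[\xi]:=\left.\frac d{dr}\right|_0\Psi(\gamma e^{r\xi},y,t)
 =\frac u2\ip{a-b}{\xi^*(y)}.
\]
Along each geodesic from $o$, the field $\xi^*$ is a Jacobi field with initial
value $\xi$ and initial derivative zero. The curvature is nonpositive, so
$|\xi^*(y)|\ge|\xi|$. Hence $\xi\mapsto\xi^*(y)$ is a bijection onto $T_yX$
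whose singular values are at least one. It follows that
\begin{equation}\label{eq:parabolic}
 \frac u2\,|a-b|\le|D\Psi|,\qquad
 (\partial_t-\Delta_y)\Psi\le\frac{|D\Psi|^2}{u}.
\end{equation}

Fix $T,\varepsilon>0$. By properness, $u$ tends to zero at infinity in
$G\times X$, uniformly for $t\le T$. Also $\Psi\le0$ at $t=0$. If
$\Psi-\varepsilon t$ were positive somewhere on $G\times X\times[0,T]$, it
would attain its maximum at a positive time. At that point $D\Psi=0$,
$\Delta_y\Psi\le0$ and $\partial_t\Psi\ge\varepsilon$, contrary to
\eqref{eq:parabolic}. Thus $\Psi\le0$.
\end{proof}

For large $t$, almost all the mass lies far from the walls of the chambers.
There we can integrate over one chamber at a time.

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
Let $f,g,F$ be continuous, compactly supported and not identically zero. The
functions $\sup_\mu F(\mu)e^{-L|\lambda-\mu|}$ are integrable on $X$ for
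$L>2|\rho|$ and decrease to $F$ as $L\to\infty$. We may therefore assume
instead that $F$ is positive, bounded and integrable, and that $\log F$ is
$L$-Lipschitz on $\fa^+$. By \eqref{eq:lip},
$F(\gamma x)\le e^{Ld(o,\gamma o)}F(x)$ for all $\gamma$ and $x$. This
inequality passes to $F_t$. Taking $\gamma\in\exp\fa$ shows that $\log F_t$ is
$L$-Lipschitz on $\fa^+$ for every $t$. Put $I=\int F=\int F_t$.

Choose $\eta>0$ so that the closed ball of radius $\eta$ about $2\rho$ lies in
the interior of $\fa^+$. Let $\Omega_t$ be the closed ball of radius $\eta t$
about $2t\rho$. For $k\in K$, define
\[
 m_1(k)=\int_{\Omega_t}f_t(ke^{\lambda}o)\,\delta(\lambda)\,d\lambda,
 \qquad
 m_2(k)=\int_{\Omega_t}g_t(ke^{-\lambda}o)\,\delta(\lambda)\,d\lambda.
\]
These functions are continuous and right $M$-invariant, so they extend to
densities on $G/P$. Dominating $f$ and $g$ by an integrable $K$-invariant
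function shows that $m_1,m_2\le C$ on $K$, with $C$ independent of $t$. By
\eqref{eq:polar}, \eqref{eq:lip} and \eqref{eq:concentration},
\[
 \int_Km_1\longrightarrow\int f,\qquad \int_Km_2\longrightarrow\int g
 \qquad(t\to\infty).
\]
In view of \eqref{eq:S}, it remains to show that
\begin{equation}\label{eq:goal}
 m_1(\gamma)\,m_2(\theta\gamma)\le(1+o(1))\,I^2
\end{equation}
uniformly in $\gamma\in G$.

The left-hand side is unchanged when $\gamma$ is multiplied on the right by an
element of $\exp\fa$. We may thus write
\[
 \gamma=kn,\qquad \theta\gamma=k'n'e^{\Theta},
 \qquad k,k'\in K,\quad n,n'\in N,\quad \Theta\in\fa.
\]
The left-hand side of \eqref{eq:goal} is then
$e^{-2\rho(\Theta)}m_1(k)m_2(k')$. There is nothing to prove unless
$e^{2\rho(\Theta)}\le C^2/I^2$. This condition confines $n$, and hence $n'$
and $\Theta$, to fixed compact sets. Indeed,
$e^{2\rho(\Theta)}=|\Ad(\theta n)v|$, where $v$ is the unit vector in the top
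exterior power of the Lie algebra of $N$. The unipotent group $\theta N$ acts
freely on the orbit of $v$, and this orbit is closed.

Let $\lambda,\lambda'\in\Omega_t$. As $t\to\infty$, the elements
$e^{-\lambda}ne^{\lambda}$ and $e^{\lambda'}\theta(n')e^{-\lambda'}$ tend
uniformly to the identity. Since $\gamma=kn=k'\theta(n')e^{-\Theta}$, we get
\[
 d(ke^{\lambda}o,\gamma e^{\lambda}o)=o(1),\qquad
 d(k'e^{-\lambda'}o,\gamma e^{\Theta-\lambda'}o)=o(1).
\]
Put $\mu=(\lambda+\lambda'-\Theta)/2$, which lies in $\fa^+$ for large $t$.
By \eqref{eq:lip},
\[
 \tfrac12\kappa(k'e^{-\lambda'}o,ke^{\lambda}o)=\mu+o(1).
\]
Moreover, $\delta=(1+o(1))e^{2\rho}$ at each of $\lambda,\lambda',\mu$.
Lemma~\ref{lem:heat} and the Lipschitz bound for $\log F_t$ now give
\[
 \sqrt{f_t(ke^{\lambda}o)\,\delta(\lambda)\;
       g_t(k'e^{-\lambda'}o)\,\delta(\lambda')}
 \le(1+o(1))\,e^{\rho(\Theta)}F_t(\mu)\,\delta(\mu).
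\]
The Pr\'ekopa--Leindler inequality on $\fa$ yields
$\sqrt{m_1(k)m_2(k')}\le(1+o(1))e^{\rho(\Theta)}I$. This is \eqref{eq:goal}.
\end{proof}

\section{Steiner symmetrization on flag manifolds}\label{sec:steiner}

\subsection{Reduction to one parabolic subgroup}

The Santal\'o property of $G/P$ depends only on the noncompact simple ideals
of $\fg$, since central and compact factors act trivially on $G/P$. The same
remark applies to the reductive group $L$ in the next lemma.

\begin{lemma}\label{lem:levi}
Let $Q\supset P$, and let $L=Q\cap\theta Q$ be its Levi subgroup. If $G/Q$ and
$L/(P\cap L)$ have the Santal\'o property, then so does $G/P$.
\end{lemma}

\begin{proof}
Let $m_1,m_2$ be densities on $G/P$ satisfying the hypothesis of
\eqref{eq:S}, and put
\[
 \widetilde m_i(\gamma)=\int_{K\cap L}m_i(\gamma k)\,dk.
\]
For fixed $\gamma$, the functions
\[
 l\longmapsto\chi_Q(l)\,m_1(\gamma l),\qquad
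 l\longmapsto\chi_Q(l)\,m_2(\theta(\gamma)l)
\]
are densities on $L/(P\cap L)$. Formula \eqref{eq:invariance} for $L$ shows
that $\widetilde m_i(\gamma l)=\chi_Q(l)^{-1}\widetilde m_i(\gamma)$. The
unipotent radical of $Q$ is contained in $N$ and normalized by $L$, so it
preserves $\widetilde m_i$. Thus $\widetilde m_1,\widetilde m_2$ are densities
on $G/Q$.

Since $\chi_Q(l)\chi_Q(\theta l)=1$, the two displayed functions satisfy the
hypothesis of \eqref{eq:S} on $L$. Hence
$\widetilde m_1(\gamma)\widetilde m_2(\theta\gamma)\le1$. Apply \eqref{eq:S}
on $G/Q$ and use $\int_K\widetilde m_i=\int_Km_i$.
\end{proof}

Taking $Q=P_1\times G_2$ in $G_1\times G_2$ shows that the Santal\'o property
passes to products.

We now write \eqref{eq:S} as a cost inequality. Let $G$ act on a Hermitian
space over $\K=\R$, $\C$ or $\Hq$, with $\theta\gamma=(\gamma^*)^{-1}$. Suppose
that $Q$ is the stabilizer of a subspace $E_0$, which is a line unless
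$\K=\R$. Let $j(\gamma,E)$ be the factor by which $\gamma$ multiplies the
volume of a frame of $E$; for a line, the volume of a frame is the length of a
vector. Suppose also that $\chi_Q(q)=j(q,E_0)^s$. Put $Y=GE_0=KE_0$, and let
$\nu$ be the $K$-invariant probability measure on $Y$.

Densities on $G/Q$ are the functions $\phi(\gamma E_0)j(\gamma,E_0)^{-s}$ with
$\phi\ge0$ continuous on $Y$. Define $\cos(E,E')=|\det(Z'^*Z)|$, where $Z,Z'$
are orthonormal frames of $E,E'$. Since $(\theta\gamma)^*\gamma$ is the
identity,
\[
 \cos(\gamma E_0,\theta(\gamma)E_0)
 =j(\gamma,E_0)^{-1}j(\theta\gamma,E_0)^{-1}.
\]
The pairs $(\gamma E_0,\theta(\gamma)E_0)$ are dense in $Y\times Y$ by the
Bruhat decomposition. Therefore the Santal\'o property of $G/Q$ is the
statement
\begin{equation}\label{eq:cost}
 \phi(E)\psi(E')\,c(E,E')^s\le1\ \text{ on }Y\times Y
 \quad\Longrightarrow\quad
 \int\phi\,d\nu\int\psi\,d\nu\le1
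\end{equation}
for continuous $\phi,\psi\ge0$, with $c=\cos$. In this notation,
\eqref{eq:invariance} becomes
\begin{equation}\label{eq:jacobian}
 \int\phi(\gamma E)\,j(\gamma,E)^{-s}\,d\nu(E)=\int\phi\,d\nu.
\end{equation}

\subsection{The Steiner condition}

Condition (b) below is a Steiner condition in the spirit of \cite{KLR}.
Reflections in hyperplanes are replaced by reflections along the fibers of a
chart.

\begin{lemma}\label{lem:steiner}
Let $\fg$ be simple, let $s\ge1$, and let $c:Y\times Y\to[0,1]$ be continuous
and $K$-invariant, with maximum one. Suppose that a subset of $Y$ of full
measure is identified with a product $S\times\R^r$ in such a way that:
\begin{enumerate}
\item[(a)] $d\nu=\Lambda(v)^{-s}\,d\zeta(z)\,dv$, where $\zeta$ is a measure on
$S$ and $\Lambda$ is positive, even and strictly convex;
\item[(b)] for all $z,z'\in S$, the function
\[
 \Gamma_{z,z'}(v,v')=c\bigl((z,v),(z',v')\bigr)\Lambda(v)\Lambda(v')
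\]
is even and convex on $\R^r\times\R^r$;
\item[(c)] the reflection $(z,v)\mapsto(z,-v)$ is induced by a linear involution
$\sigma$, and conjugation by $\sigma$ acts as $(-1)^i$ on $\fg_i$ for a
nontrivial grading $\fg=\fg_{-1}\oplus\fg_0\oplus\fg_1$ with
$\theta\fg_i=\fg_{-i}$.
\end{enumerate}
Then \eqref{eq:cost} holds.
\end{lemma}

\begin{proof}
Fix $C>0$. Consider the measurable pairs $0\le\phi,\psi\le C$ which satisfy the
hypothesis of \eqref{eq:cost} almost everywhere. This class is weak-$*$
compact, because tensor products of bounded weak-$*$ convergent sequences
converge weak-$*$. The functional $\int\phi\int\psi$ therefore attains its
positive maximum. Among the maximizers, choose one which minimizes the lower
semicontinuous functional $\int(\phi^2+\psi^2)\,d\nu$. It suffices to show that
this pair is constant, since $\max c=1$ then gives $\phi\psi\le1$.

Put $a=\phi\Lambda^{-s}$ and $b=\psi\Lambda^{-s}$. For $t>0$, let $A_{z,t}$ be
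the closed convex hull of the essential support of $\{v:a(z,v)>t\}$, and
define $B_{z,t}$ in the same way from $b$. Their support functions are
measurable in $(z,t)$. Set
\[
 A^\sharp_{z,t}=\tfrac12(A_{z,t}-A_{z,t}),\qquad
 a^\sharp(z,v)=\sup\bigl(\{0\}\cup\{t:v\in A^\sharp_{z,t}\}\bigr),
\]
and define $B^\sharp_{z,t}$ and $b^\sharp$ likewise.

For almost every $(z,z')$, the constraint and the convexity of $\Gamma_{z,z'}$
give $tt'\,\Gamma_{z,z'}^s\le1$ on $A_{z,t}\times B_{z',t'}$ for all $t,t'$.
By evenness and convexity, the same bound holds on
$A^\sharp_{z,t}\times B^\sharp_{z',t'}$. The sublevel sets of $\Lambda$ are
compact, convex and symmetric, so $a^\sharp,b^\sharp\le C\Lambda^{-s}$. Thus
$\phi^\sharp=a^\sharp\Lambda^s$ and $\psi^\sharp=b^\sharp\Lambda^s$ belong to
our class.

The Brunn--Minkowski inequality gives
\[
 |A^\sharp_{z,t}|\ge|A_{z,t}|\ge|\{v:a(z,v)>t\}|.
\]
Integrating in $z$ and $t$, we get $\int\phi^\sharp\ge\int\phi$, and similarly
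for $\psi$. By maximality, equality holds for almost every $(z,t)$. By the
equality case of Brunn--Minkowski, almost every non-null level set is, up to a
null set, a translate $p_{z,t}+A^\sharp_{z,t}$. Now
\[
 \int\phi^2\,d\nu=\int_S\int_0^\infty2t
 \int_{p_{z,t}+A^\sharp_{z,t}}\Lambda^s\,dv\,dt\,d\zeta.
\]
The function $\Lambda^s$ is even and strictly convex, so the innermost integral
is uniquely minimized at $p_{z,t}=0$. The same applies to $\psi$. Our choice of
the pair forces $\phi=\phi^\sharp$ and $\psi=\psi^\sharp$, so both functions are
invariant under $\sigma$.

Every $K$-translate of the pair has the same extremal properties. The pair is
therefore invariant under all $k\sigma k^{-1}$ with $k\in K$. Let
$\fk^-=\{\xi+\theta\xi:\xi\in\fg_1\}$. For $\xi\in\fk^-$ we have
$\sigma e^\xi\sigma e^{-\xi}=e^{-2\xi}$. Hence the Lie algebra of the
stabilizer of the pair contains the ideal of $\fk$ generated by $\fk^-$. The
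orthogonal complement of this ideal in $\fk$ lies in $\fg_0$ and commutes with
$\fk^-$. It then commutes with $\fg_1$ and $\fg_{-1}$, which generate $\fg$,
and so it is zero. Since $K$ is connected, $\phi$ and $\psi$ are
$K$-invariant, and hence constant.
\end{proof}

\subsection{The classical real groups}

\begin{proposition}\label{prop:real}
Let $\fg$ be a simple Lie algebra in \eqref{eq:list}. There is a proper
parabolic subgroup $Q$ such that $G/Q$ has the Santal\'o property, and such
that every noncompact simple ideal of its Levi subalgebra is again in
\eqref{eq:list}.
\end{proposition}

\begin{proof}
Write $d_\K=\dim_\R\K$. We distinguish three cases.

\emph{Special linear groups.} For $G=SL_n(\K)$, let $E_0$ be a line. The Levi
subgroup has semisimple part $SL_{n-1}(\K)$, up to a compact factor, and
$s=d_\K n$. Lift $\phi,\psi$ to even functions on the unit sphere of
$\K^n=\R^s$. The hypothesis of \eqref{eq:cost} says that the symmetric star
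sets with radial functions $\phi^{1/s}$ and $\psi^{1/s}$ satisfy
$\Rea(y^*x)\le1$. The conclusion is the Blaschke--Santal\'o inequality in polar
coordinates, as in \cite[Theorem~8.1]{KLR}.

In the other two cases, $G$ preserves a form $h(x,y)=x^*Jy$, where $J$ is
unitary and commutes with $K$. The space $Y$ consists of isotropic subspaces,
and $J$ preserves $Y$ and $\nu$. Replacing $\psi$ by $\psi\circ J$, we may prove
\eqref{eq:cost} for $c(E,E')=\cos(E,JE')$. For arbitrary frames $Z,Z'$ of
$E,E'$, with volumes $\Lambda,\Lambda'$, we have
\begin{equation}\label{eq:gram}
 c(E,E')\,\Lambda\Lambda'=|\det h(Z,Z')|.
\end{equation}
If a subgroup of $G$ maps a chosen family of frames to itself, then
\eqref{eq:jacobian} shows that it preserves the measure $\Lambda^s\nu$.

\emph{Split forms.} On $\K^n\oplus\K^n$, let
\[
 h\bigl((\alpha,\beta),(\alpha',\beta')\bigr)
 =\alpha^*\beta'+\epsilon\,\beta^*\alpha',\qquad \epsilon=\pm1.
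\]
The choices $(\K,\epsilon)=(\R,-),(\R,+),(\C,+),(\Hq,+),(\Hq,-)$ give
$\mathfrak{sp}_{2n}(\R)$, $\mathfrak{so}(n,n)$, $\mathfrak{su}(n,n)$,
$\mathfrak{sp}(n,n)$ and $\mathfrak{so}^*(4n)$. Let $Y$ be the space of
isotropic lines. Then
\[
 s=2d_\K(n-1)+2\dim_\R\{x\in\K:\bar x=-\epsilon x\}\ge1.
\]
Up to central and compact factors, the Levi subalgebra belongs to the same
family, with $n-1$ in place of $n$. The nonsimple members $\mathfrak{so}(2,2)$
and $\mathfrak{so}^*(4)$ have only $\mathfrak{sl}_2(\R)$ as noncompact simple
ideals.

Almost every line is spanned by a vector $(\alpha,\beta)$ with $|\alpha|=1$,
which we take as its frame. Let $S=\K P^{n-1}$, and choose $\alpha$ measurably
in terms of $z=[\alpha]$. The vector $\beta$ ranges over the real subspace
$\{\alpha^*\beta+\epsilon\beta^*\alpha=0\}$, which we identify isometrically
with $\R^r$. Thus $\Lambda=(1+|\beta|^2)^{1/2}$.

The maps $(\alpha,\beta)\mapsto(\alpha,\beta+T\alpha)$ with $T^*=-\epsilon T$
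belong to $G$. They induce every translation of a given fiber: for $\beta$ in
that fiber, take
\[
 T=\beta\alpha^*-\epsilon\alpha\beta^*-\alpha(\alpha^*\beta)\alpha^*,
\]
so that $T\alpha=\beta$. The smooth measure $\Lambda^s\nu$ is invariant under
these maps, which proves (a). By \eqref{eq:gram}, $\Gamma$ is the modulus of a
real-linear function of $(\beta,\beta')$, which proves (b). Condition (c) holds
for $\sigma(\alpha,\beta)=(\alpha,-\beta)$ and the block grading.

\emph{The groups $SO(p,q)$ with $1\le p<q$.} Let $Y$ be the space of isotropic
$p$-planes. Here $s=q-1$, and the only possible noncompact simple ideal of the
Levi subalgebra is $\mathfrak{sl}_p(\R)$. Write the space as
$\R e\oplus V_0\oplus\R e'$, where $e,e'$ are unit vectors exchanged by $J$.
Let $V_0^\pm$ be the eigenspaces of $J$ in $V_0$. For $w\in V_0$, define
$\tau_w\in G$ by
\[
 \tau_we=e,\qquad \tau_wx=x-h(w,x)e\quad(x\in V_0),\qquad
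 \tau_we'=e'+w-\tfrac12h(w,w)e.
\]
These maps satisfy $\tau_w\tau_{w'}=\tau_{w+w'}$.

Almost every $E\in Y$ contains a vector with $e'$-coefficient one. This vector
is isotropic, so it equals $\tau_we'$ for some $w$. Hence
$E=\tau_w(z\oplus\R e')$ for an isotropic $(p-1)$-plane $z\subset V_0$. The
plane $z$ is determined by $E$, and $w$ is determined modulo $z$. Since
$V_0=z\oplus V_0^-$, there is a unique choice $w=v\in V_0^-$. This defines the
chart. Use the frame $\tau_v(x_1,\ldots,x_{p-1},e')$, where $(x_i)$ is an
orthonormal basis of $z$.

Every element of $Y$ is the graph of an isometry $U$ from the positive to the
negative eigenspace of $J$. The volume of a frame is therefore a fixed multiple
of the volume of its projection to $V_0^+\oplus\R(e+e')$. Modulo $e+e'$, the
projection of $\tau_vx_i$ does not depend on $v$, while $\tau_ve'$ projects to
$\frac12(1+\frac12|v|^2)(e+e')$. Thus $\Lambda=1+\frac12|v|^2$. Invariance under
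$\tau_w$ for $w\in V_0^-$ proves (a).

With $w=v'-v$, the determinant in \eqref{eq:gram} is
\[
 \det\begin{pmatrix}
 h(x_i,x_l')&h(x_i,w)\\
 -h(w,x_l')&-\frac12h(w,w)
 \end{pmatrix}.
\]
This is a quadratic form in $w$, and it does not change sign. Indeed, for
frames which project to a fixed orthonormal basis of the positive eigenspace,
the corresponding determinant is $\det(\mathrm{Id}-U^TU')$. It is nonnegative
because $U^TU'$ is a contraction. Our frames depend continuously on $v,v'$, so
their orientations relative to these frames are constant. The modulus of a
semidefinite quadratic form is even and convex, which proves (b). Finally, (c)
holds with $\sigma=-1$ on $V_0$ and $\sigma=1$ on $\R e\oplus\R e'$, where
$\fg_1$ is the Lie algebra of $\{\tau_w:w\in V_0\}$.
\end{proof}

\section{Complex groups and the proof of the main theorem}\label{sec:complex}

We use two results from \cite{Ber}. Let $Y$ be a Fano manifold with a smooth
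positively curved metric on its anticanonical bundle. Let $\omega$ be the
curvature and $\nu$ the volume form defined by this metric. Let
$\Sigma=\{0<\Rea\tau<1\}$, and let $u_0,u_1$ be bounded
$\omega$-plurisubharmonic functions on $Y$.

First, there is a largest bounded $\omega$-plurisubharmonic function $u$ on
$\Sigma\times Y$ with boundary values at most $u_0$ and $u_1$. It depends on
$\tau$ only through $t=\Rea\tau$, is uniformly Lipschitz in $t$, and attains
these boundary values. Second, Berndtsson's theorem states that
\begin{equation}\label{eq:berndtsson}
 t\longmapsto-\log\int_Ye^{-u_t}\,d\nu\quad\text{is convex on }[0,1].
\end{equation}

\begin{proposition}\label{prop:complex}
If $G$ is a complex semisimple group, then $G/P$ has the Santal\'o property.
\end{proposition}

\begin{proof}
Let $E_0$ be the top complex exterior power of the Lie algebra of $N$, and let
$V$ be the span of its orbit in the exterior algebra of $\fg$. Then
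$Y=G/P\subset\mathbb P(V)$ is anticanonically embedded, and $s=2$. The
Fubini--Study metric is $K$-invariant, so its volume form on $Y$ is a multiple
of $\nu$. We represent points of $Y$ by unit vectors, so that
$c(z,w)=|\ip zw|$.

Let $\phi,\psi$ be nonzero and satisfy the hypothesis of \eqref{eq:cost}. Put
\[
 u_0(z)=\log\sup_{w\in Y}\psi(w)|\ip zw|^2,\qquad
 u_1(w)=\log\sup_{z\in Y}e^{-u_0(z)}|\ip zw|^2.
\]
Every nonempty open subset of $Y$ spans $V$. Thus each $e^{u_i/2}$ is the
restriction of a norm, and $u_0,u_1$ are continuous and
$\omega$-plurisubharmonic. Moreover,
\[
 \phi\le e^{-u_0},\qquad \psi\le e^{-u_1},\qquad
 u_0(z)+u_1(w)\ge\log|\ip zw|^2.
\]
Let $u_t$ be the envelope described above. For $z\in V$, define
\[
 n_t(z)=\log\sup_{w\in Y}e^{-u_{1-t}(w)}|\ip zw|^2.
\]
This function is continuous for $z\ne0$.

We claim that $n_{\Rea\tau}(z)$ is plurisubharmonic on $\Sigma\times V$. For
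fixed $\tau$, it is twice the logarithm of a norm. Every other complex line is
the graph of an affine map $z(\tau)$. Let $D$ be a closed disc in $\Sigma$, and
let $H$ be continuous on $D$ and harmonic inside, with
$H(\tau)\ge n_{\Rea\tau}(z(\tau))$ on $\partial D$. The function
\[
 \log|\ip{z(\tau)}w|^2-H(\tau)
\]
is $\omega$-plurisubharmonic in the variables $(1-\bar\tau,w)$. For
$\tau\in\partial D$, it is at most $u_{1-\Rea\tau}(w)$. The same bound holds
for $\tau\in D$, since otherwise taking the maximum with $u$ over the reflected
disc would produce a larger competitor for the envelope. Hence
$n_{\Rea\tau}(z(\tau))\le H(\tau)$ on $D$, which proves the claim.

The restriction of $n$ to $\Sigma\times Y$ is thus bounded and
$\omega$-plurisubharmonic, with $n_0\le u_0$ and $n_1\le u_1$. Therefore
$n_t\le u_t$. Taking $t=1/2$ and $w=z$ gives
$-u_{1/2}\le n_{1/2}\le u_{1/2}$, so $u_{1/2}\ge0$. By \eqref{eq:berndtsson},
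\[
 \int\phi\,d\nu\int\psi\,d\nu
 \le\int e^{-u_0}\,d\nu\int e^{-u_1}\,d\nu
 \le\left(\int e^{-u_{1/2}}\,d\nu\right)^2\le1.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:flag} and~\ref{thm:PL}]
We use induction on $\dim G/P$, the case of a point being trivial. Since the
Santal\'o property passes to products, we may assume that $\fg$ is simple. If
it is complex, apply Proposition~\ref{prop:complex}. Otherwise, apply
Lemma~\ref{lem:levi} to the subgroup given by Proposition~\ref{prop:real},
using the induction hypothesis for its Levi subgroup. This proves
Theorem~\ref{thm:flag}, and Theorem~\ref{thm:transfer} then gives
Theorem~\ref{thm:PL}.
\end{proof}

\section{Equality cases and examples}\label{sec:equality}

\subsection{Equality and the isodiametric inequality}

\begin{proposition}\label{prop:equality}
In Theorem~\ref{thm:PL}, suppose that $f,g,F$ are upper semicontinuous, with
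compact support and positive integrals. If equality holds in \eqref{eq:PL},
then there are $\gamma\in G$ and $c>0$ such that
\[
 f(\gamma y)=cF(y),\qquad g(\gamma\iota y)=c^{-1}F(y)
 \qquad\text{for almost every }y.
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:heat} and conservation of mass, $f_1,g_1,F_1$ also give
equality. We claim that they satisfy \eqref{eq:hyp} with equality at some pair
of points. For $x\in B(o,1)$ and $r=d(o,y)$, the bounds \eqref{eq:gaussian}
give
\[
 F_1\bigl(\tfrac12\kappa(y,x)\bigr)^2\ge e^{-r^2/6-O(r+1)},\qquad
 f_1(x)g_1(y)\le e^{-r^2/5+O(r+1)}.
\]
The ratio of the two sides of \eqref{eq:hyp} thus tends to infinity with $r$.
If the claim failed, this ratio would be at least $1+\varepsilon$ for all
$x\in B(o,1)$ and $y\in X$. We could then multiply $f_1$ by $1+\varepsilon$ on
that ball, contradicting Theorem~\ref{thm:PL}.

In the notation of Lemma~\ref{lem:heat}, we now have $\Psi\le0$ everywhere and
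$\Psi(\gamma,y_0,1)=0$ for some $\gamma$ and $y_0$. Fix this $\gamma$. A smooth
nonpositive function satisfies $|D\Psi|^2\le C|\Psi|$ locally. Hence
\eqref{eq:parabolic} gives
\[
 (\partial_t-\Delta_y+C)\Psi\le0
\]
on each compact subset of $X\times(0,1]$, with $C$ depending on the subset. By
the strong maximum principle, $\Psi(\gamma,y,t)=0$ on $X\times(0,1]$.

All these points are maxima of $\Psi$, so $D\Psi=0$ there, and
\eqref{eq:parabolic} gives $a=b$. Therefore $f_t(\gamma y)$ and
$g_t(\gamma\iota y)$ are proportional as functions of $y$, and their product is
$F_t(y)^2$. The constants do not depend on $t$, by conservation of mass. Let
$t\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:iso}]
Apply Theorem~\ref{thm:PL} to $f=\mathbf1_A$, $g=\mathbf1_B$ and
$F=\mathbf1_{\{\|\lambda\|\le R\}}$. This gives the inequality. A ball of
radius $R$ gives equality, by the triangle inequality.

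Conversely, suppose that equality holds. By Proposition~\ref{prop:equality},
$A$ and $B$ agree up to null sets with the same ball $B(x_0,R)$. They are
closed, so they contain it. A point outside this ball has the form
$\gamma e^\lambda o$, with $\gamma o=x_0$ and $\|\lambda\|>R$. Its distance from
the point $\gamma e^{-R\lambda/\|\lambda\|}o$ of the ball is
$\|\lambda\|+R>2R$. Hence $A=B=B(x_0,R)$.
\end{proof}

\subsection{Examples and sharpness}

\begin{example}
Let $F$ be the restriction of an integrable log-concave function on $\fa$ which
is invariant under the Weyl group, and assume that $F$ is integrable on $X$.
The vector $\kappa(y,x)$ lies in the convex hull of the Weyl orbit of
$\kappa(o,x)+\kappa(o,\iota y)$. It follows that $f=F$ and $g=F\circ\iota$
satisfy \eqref{eq:hyp}, and they give equality in \eqref{eq:PL}. In particular,
on an admissible space,
\[
 f(x)g(y)\le e^{-d(x,y)^2/4}
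 \quad\Longrightarrow\quad
 \int f\int g\le\left(\int e^{-d(o,x)^2/2}\,dx\right)^2,
\]
and the bound is attained.
\end{example}

\begin{example}
Let $X$ be the cone of real positive definite $n\times n$ matrices, with the
invariant measure $d\mu=(\det x)^{-(n+1)/2}dx$. Write $\lambda(x)$ for the
ordered eigenvalues. Inversion preserves $\mu$, so Theorem~\ref{thm:PL} reads
\[
 f(x)g(y)\le F\bigl(\sqrt{\lambda(xy)}\bigr)^2
 \quad\Longrightarrow\quad
 \int f\,d\mu\int g\,d\mu\le\left(\int F(\lambda(x))\,d\mu\right)^2.
\]
For $n=1$, this is the multiplicative Pr\'ekopa--Leindler inequality which is
used on orthants in \cite{KLR}.

Theorem~\ref{thm:iso} applies to the affine-invariant Riemannian distance
$(\sum_i\log^2\lambda_i(y^{-1}x))^{1/2}$ and to the Thompson distance
$\max_i|\log\lambda_i(y^{-1}x)|$. In the second case it has the following form.
Let $r>1$, and let $A$ be a compact set such that $x\preceq ry$ for all
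$x,y\in A$. Then
\[
 \mu(A)\le\mu\{x:\mathrm{Id}\preceq x\preceq r\,\mathrm{Id}\},
\]
with equality only for the order intervals $\{x:x_0\preceq x\preceq rx_0\}$.
\end{example}

\section{The remaining real forms}\label{sec:remaining}

Theorem~\ref{thm:flag} does not cover $\mathfrak{su}(p,q)$ and
$\mathfrak{sp}(p,q)$ with $p\ne q$, the algebras $\mathfrak{so}^*(4n+2)$, or
the exceptional real forms without a complex structure. For these algebras we
have not verified the hypotheses of Lemma~\ref{lem:steiner}.

Admissibility entered the proofs only through the Santal\'o property.
Theorem~\ref{thm:transfer} holds for every symmetric space of noncompact type,
and the proofs of Proposition~\ref{prop:equality} and Theorem~\ref{thm:iso}
apply whenever its conclusion does. To extend all our results to a further
space, it is therefore enough to prove \eqref{eq:S} on its flag manifold. One
may ask whether \eqref{eq:S} holds on $G/P$ for every real semisimple group.

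\end{document}
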